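# A priori bounds without combinatorics

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper starts from Lyubich's Rigidity Theorem [L]. That theorem, and the local connectivity of Julia sets that accompanies it, rest on *a priori bounds*: annuli of definite modulus around the little Julia sets. Such bounds fail for some quadratic polynomials. Where they are known, they have been obtained one combinatorial class at a time:

- for primitive renormalizations of several types [K, KL1, KKL];
- for all renormalizations of bounded type [DL1];
- in a modified form, for polynomials with a neutral fixed point [DL2, DLZ].

The underlying difficulty is to control the pull-back of a disk along a long orbit. The Koebe Theorem does this if the disk avoids the postcritical set. We show that it is enough for the disk to avoid *the orbit itself*.

Let $z_0\mapsto z_1\mapsto\dots\mapsto z_n$ be an orbit of $f$, and let $W_n\ni z_n$ be a domain. The *pull-backs* of $W_n$ along the orbit are the components $W_j\ni z_j$ of $f^{-(n-j)}W_n$.

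**A Priori Bounds Theorem.** *For every $d\ge2$ and $\gamma>0$ there is an $\epsilon>0$ with the following property. Let $f$ be a polynomial of degree $d$. Assume that the disk $D(z_n,r)$ contains none of the points $z_1,\dots,z_{n-1}$ and no attracting periodic point. Then the pull-backs $W_0,\dots,W_{n-1}$ of $W_n=D(z_n,\epsilon r)$ are pairwise disjoint,*
$$\operatorname{diam}W_j\le\gamma\,(r+|z_j-z_n|),\qquad 0\le j<n,$$
*and $f^n:W_0\to W_n$ has degree at most $2^{d-1}$.*

*The same holds for any rational map of degree $d$, in the spherical metric, provided $z_n\in J(f)$ and $r\le r_0$. In this case $\epsilon$ and $r_0$ depend on $f$ and $\gamma$, and the degree is at most $2^{2d-2}$.*

Nothing is assumed about the critical orbits, which may be dense in $D(z_n,r)$. The map may have Cremer points or be infinitely renormalizable of any type.

Dudko [Du, §1] conjectured that the rescaled first return maps of $P_c:z\mapsto z^2+c$ to the disks $D(c,\eta)$ are precompact, uniformly over $c\in\partial M$ and $\eta>0$. He also predicted that along a subsequence they either become infinitely expanding or have a geometric limit. The conjecture is stated there informally. Here is the form in which we prove it.

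In the coordinate $z=c+\eta w$, the iterate $P_c^n$ becomes $\Phi_n^2$, where
$$\Phi_n(w)=\eta^{-1/2}P_c^{n-1}(c+\eta w).$$
Let $n(w)$ be the first return time of $w\in\mathbb D$ to $\mathbb D$. Put $R(w)=\Phi_{n(w)}(w)^2$ and $\lambda(w)=|\Phi'_{n(w)}(w)|$.

**Corollary I.** *For every $\delta\in(0,1)$ there is an $a>0$ such that the following holds for all $P_c$ without attracting cycles and all $\eta>0$. If $|R(w)|\le1-\delta$, then $\lambda(w)\ge a$, and $\Phi_{n(w)}$ is univalent and bounded by $1$ on $D(w,a/\lambda(w))$.*

*Consequently, any sequence $(c_k,\eta_k)$ has a subsequence along which one of two things happens. Either $\lambda\to\infty$ uniformly on $\{|R|\le1-\delta\}$ for every $\delta$, or some branches of $R$ converge on a disk to a non-constant map.*

For Douady–Hubbard renormalizations we obtain a bound that does not depend on the combinatorial type.

**Corollary II.** *There are absolute constants $\epsilon,C>0$ with the following property. Let $P_c$ have no attracting cycles and be renormalizable with period $p>1$ and little filled Julia set $K\ni0$. Let $c_j=P_c^j(0)$, and assume that $r=\min_{0<j<p}|c_p-c_j|$ is positive. Then $P_c^p$ maps a topological disk around $0$ onto $D(c_p,\epsilon r)$ with degree two. Moreover, it has a quadratic-like restriction around $K$ of modulus at least*
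$$\frac1{4\pi}\log\frac r{\operatorname{diam}K}-C,$$
*whenever this number is positive.*

Our second theorem deals with the expanding regime. For a rational map $f$, let $\operatorname{Crit}$ be the set of critical points in $J(f)$, and let $CV=f(\operatorname{Crit})$. For $c\in\operatorname{Crit}$, let $\tilde B(c,s)$ be the component of $f^{-1}B(f(c),s)$ containing $c$.

Following Rivera-Letelier [R], call $f$ *backward contracting* if for every $A>1$ the following holds for all small $\delta>0$: for $c\in\operatorname{Crit}$, every pull-back of $\tilde B(c,A\delta)$ that comes within $\delta$ of $CV$ has diameter less than $\delta$.

**Local Connectivity Theorem.** *Let $f$ be a rational map of degree at least two without parabolic cycles. Assume that $|Df^n(v)|\to\infty$ for every $v\in CV$. Then $f$ is backward contracting, and the $n$-fold pull-backs of small disks centered on $J(f)$ shrink uniformly as $n\to\infty$. The map has no Cremer points and no rotation domains. If $J(f)$ is connected, then it is locally connected.*

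No rate of growth is required. Rivera-Letelier [R] proved that the Julia set of a backward contracting rational map without parabolic cycles has zero area unless it is the whole sphere. Thus:

**Corollary III.** *Under the same assumptions, $J(f)$ has zero area or is the whole sphere.*

These results fall short of MLC, and of the conjecture in [L] that the secondary limbs condition implies quadratic-like bounds. Corollary II gives a definite modulus only when the little Julia set is small compared with $r$. We also say nothing about the parameter version of Dudko's conjecture.

The paper is organized as follows. In §2 we prove the A Priori Bounds Theorem. We pull the disk back, and at each step cut off whatever has re-entered it. The Main Lemma bounds the cost of a cut by an area, and the areas involved are disjoint. In §3 we derive Corollaries I and II. In §4, which is independent of §2, we prove the Local Connectivity Theorem by an induction along the critical orbits. The Appendix collects the classical facts that we use.

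Let us comment on earlier work. The closest predecessor of the bound $\lambda\ge a$ is an estimate of Levin, Przytycki and Shen [LPS], which deteriorates with the return time. Shrinking a domain gradually while pulling it back is an idea of Przytycki [P]; it is usually paid for by a summability condition. That disjoint domains cannot all enter a disk with definite width is the length-area principle behind the Denjoy–Carleman–Ahlfors Theorem. It also underlies the Quasi-Additivity Law [KL2].

The implication from large derivatives to backward contraction is known for interval maps [BRSS]. It is also known for finitely renormalizable polynomials with only hyperbolic cycles [LS], where the proof uses puzzles. For general rational maps it was known, to my knowledge, only under a summability condition [R]; see also [GS, RS]. The induction in §4 is related in spirit to Mañé's proof of his theorem on non-recurrent critical points [Ma].

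**Notations and terminology.** $D(z,r)$ is a Euclidean disk and $B(z,r)$ is a spherical one. We write $tB$ for the concentric disk with $t$ times the radius of $B$. Also, $\mathbb D_t=D(0,t)$ and $\mathbb D=\mathbb D_1$.

For a simply connected domain $U$ with base point $z$, let $\psi:(\mathbb D,0)\to(U,z)$ be a Riemann map. We put $\operatorname{rad}U=|\psi'(0)|$ and $U[t]=\psi(\mathbb D_t)$.

## 2. Pull-backs with cuts

### 2.1. The cost of a cut

Let $\Delta=\mathbb D_{1/2}$.

**Main Lemma.** *Let $U\subset\mathbb C$ be a simply connected domain that does not contain $\bar\Delta$, with a base point $z$, $|z|\ge1$. Let $V$ be the component of $U\setminus\bar\Delta$ containing $z$. Then $V$ is simply connected, and*
$$\log\frac{\operatorname{rad}U}{\operatorname{rad}V}\le\frac{128}\pi\,\operatorname{area}(U\cap\mathbb D).$$

*Proof.* The complement of $U\setminus\bar\Delta$ in the sphere is a union of two connected sets that intersect. Hence $V$ is simply connected.

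Replacing $U$ by $U[t]$ and letting $t\to1$, we may assume that $\partial U$ is an analytic curve transverse to $\partial\Delta$. Let $G$ be the Green function of $U$ with pole at $z$.

We first check that
$$G\le4\quad\text{on } U\cap\mathbb D_{3/4}.\tag{2.1}$$
Since $U$ omits a point of $\bar\Delta$, the Koebe $1/4$-Theorem gives $\operatorname{rad}U\le6|z|$. Let $x\in U\cap\mathbb D_{3/4}$ and $t=e^{-G(x)}$. By the growth theorem,
$$\frac{|z|}4\le|x-z|\le\frac{6|z|\,t}{(1-t)^2}.$$
So $t>1/26$, which proves (2.1).

Let $G_V$ be the Green function of $V$ with pole at $z$, extended by zero, and let $H=G-G_V$. The function $H$ is harmonic in $U\setminus\bar\Delta$, equals $G$ on $U\cap\bar\Delta$, and vanishes on $\partial U$. Moreover,
$$H(z)=\log(\operatorname{rad}U/\operatorname{rad}V).$$
Green's formula gives $\int_U\nabla G\cdot\nabla H=2\pi H(z)$ and $\int_V\nabla G_V\cdot\nabla H=0$. Subtracting, we get
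$$2\pi H(z)=\int_U|\nabla H|^2 .$$

Take a Lipschitz function $\chi$ that equals $1$ on $\bar\Delta$, vanishes outside $\mathbb D_{3/4}$, and satisfies $|\nabla\chi|\le4$. Then $\chi G$ agrees with $H$ on $U\cap\bar\Delta$ and on $\partial U$. By the Dirichlet principle,
$$2\pi H(z)\le\int_U|\nabla(\chi G)|^2=\int_UG^2|\nabla\chi|^2+\int_U\nabla G\cdot\nabla(\chi^2G).$$
The last integral vanishes, since $G$ is harmonic on the part of $U$ where $\chi\ne0$, and $\chi^2G=0$ on $\partial U$. By (2.1), the preceding one is at most $256\operatorname{area}(U\cap\mathbb D)$. ∎

### 2.2. Proof of the A Priori Bounds Theorem for polynomials

We may assume that $\gamma<1$. Normalize so that $z_n=0$ and $r=1$. Then $|z_j|\ge1$ for $0<j<n$.

Put $V_n=\Delta$. For $j=n-1,\dots,0$, define domains with base point $z_j$ as follows:

- $U_j$ is the component of $f^{-1}V_{j+1}$ containing $z_j$;
- for $j>0$, $V_j$ is the component of $U_j\setminus\bar\Delta$ containing $z_j$.

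No $U_j$ contains $\bar\Delta$. Otherwise $f^{n-j}$ would map $\bar\Delta$ into $\Delta$ and would have an attracting fixed point there. Components of polynomial preimages of simply connected domains are simply connected. So, by the Main Lemma, all the $U_j$ and $V_j$ are simply connected.

**Lemma 2.1.** *The domains $U_0,\dots,U_{n-1}$ are pairwise disjoint.*

*Proof.* Let $x\in U_j\cap U_k$ with $j<k$. Then $f^{n-k}(x)$ lies both in $V_n=\Delta$ and in $V_{j+n-k}$. But $0<j+n-k<n$, so the latter domain is disjoint from $\Delta$. ∎

The areas in the Main Lemma therefore add up to at most $\pi$, and
$$\prod_{0<j<n}\frac{\operatorname{rad}V_j}{\operatorname{rad}U_j}\ge\kappa:=e^{-128}.\tag{2.2}$$

Fix $j<n$, and decompose $f^{n-j}:U_j\to\Delta$ as
$$U_j\xrightarrow{f}V_{j+1}\hookrightarrow U_{j+1}\xrightarrow{f}V_{j+2}\hookrightarrow\cdots\xrightarrow{f}V_n .$$
In Riemann coordinates each arrow is a self-map of $\mathbb D$ fixing $0$. The inclusions are univalent, and the product of the moduli of their derivatives at $0$ is at least $\kappa$.

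An arrow $f:U_i\to V_{i+1}$ is a Blaschke product of degree at most $d$. It is a rotation unless $U_i$ contains a critical point. By Lemma 2.1, this happens at most $d-1$ times.

Grouping the consecutive univalent arrows, we obtain a composition of at most $2d-1$ maps. Each is either a Blaschke product of degree at most $d$, or a univalent map with derivative of modulus at least $\kappa$ at $0$.

Let $t=\gamma/32$. Applying Lemma 5.1 of the Appendix to each factor, we find an $\epsilon=\epsilon(d,\gamma)>0$ such that the component of
$$\{x\in U_j:\ |f^{n-j}(x)|<\epsilon\}$$
containing $z_j$ lies in $U_j[t]$. This component is compactly contained in $U_j$, so it is the whole pull-back $W_j$.

Since $U_j$ omits a point of $\bar\Delta$, the Koebe theorems give
$$\operatorname{diam}W_j\le8t\operatorname{rad}U_j\le32t\,(|z_j|+\tfrac12)\le\gamma(1+|z_j|).$$

The domains $W_j\subset U_j$ are pairwise disjoint by Lemma 2.1. If $W_j$ contains $m_j$ critical points, counted with multiplicity, then $f:W_j\to W_{j+1}$ has degree $1+m_j\le2^{m_j}$. Since $\sum m_j\le d-1$, the degree of $f^n$ on $W_0$ is at most $2^{d-1}$. ∎

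### 2.3. Rational maps

Fix two disjoint cycles of period at least two. One of them stays a definite distance away from $z_n$, so for small $r_0$ all pull-backs of $B(z_n,r)$ omit it. Send $z_n$ to $0$ and a point of that cycle to $\infty$, by a Möbius map from a compact family. Then rescale, so that $\mathbb D$ corresponds to a subdisk of $B(z_n,r)$ of comparable size.

Run the construction of §2.2. No $U_j$ contains $\bar\Delta$, because $z_n\in J(f)$. The only new issue is simple connectivity of $U_j$, which is guaranteed when $V_{j+1}$ contains at most one critical value.

So, whenever $V_{j+1}$ contains two critical values, we replace it by $V_{j+1}[1/2]$. By (5.2), the original domain contains a disk centered at $z_{j+1}\in J(f)$ whose radius is comparable with the spherical diameter of the new one. An iterate of $f$ maps this disk into $B(z_n,r_0)$. By (5.3), its radius tends to zero with $r_0$. Thus for small $r_0$ the new domain contains at most one critical value.

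Lemma 2.1 still holds, so fewer than $d$ replacements occur. Hence (2.2) holds with $\kappa=2^{-d}e^{-128}$. The rest of §2.2 goes through with $2d-2$ critical points in place of $d-1$. Finally, for small $\gamma$ the Euclidean estimate of the diameters implies the spherical one, up to a factor depending only on $f$. ∎

## 3. Renormalizations of quadratic polynomials

### 3.1. First return maps

*Proof of Corollary I.* Let $z_0=c+\eta w$ and $n=n(w)$. Apply the theorem with $r=\delta\eta$ and $\gamma=\delta/10$. This is legitimate, since $D(z_n,r)\subset D(c,\eta)$.

For $0<j<n$ we have $|z_j-c|\ge\eta$, and hence $r+|z_j-z_n|\le3|z_j-c|$. Therefore
$$W_j\cap D(c,(1-3\gamma)\eta)=\emptyset,\qquad0<j<n.\tag{3.1}$$
In particular, these domains omit the critical value. So $P_c^{n-1}:W_0\to W_{n-1}$ is conformal.

Since $|z_{n-1}|<\sqrt\eta$, the domain $W_{n-1}$ contains $D(z_{n-1},b\sqrt\eta)$, where $b=\epsilon\delta/3$. Also, $\operatorname{diam}W_0\le3\gamma\eta<\eta$. Thus an inverse branch of $\Phi_n$ maps $D(\Phi_n(w),b)$ univalently into $D(w,1)$.

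By the Schwarz Lemma, $\lambda(w)\ge b$. By the Koebe $1/4$-Theorem, the image of this branch contains $D(w,b/(4\lambda(w)))$. On that disk $|\Phi_n|<1$, because $W_n\subset D(c,\eta)$. So $a=b/4$ works.

We turn to compactness. By (3.1), every point $w'\in\mathbb D\cap D(w,a/\lambda(w))$ with $|R(w')|\le1-\delta$ has the same return time as $w$. Fix $L$, and consider the set
$$E_{\delta,L}=\{w\in\mathbb D:\ |R(w)|\le1-\delta,\ \lambda(w)\le L\}.$$
Take a maximal $a/(2L)$-separated subset $\{w_i\}$ of it. The number of points $w_i$ is bounded in terms of $\delta$ and $L$.

On $E_{\delta,L}\cap D(w_i,a/L)$ the return map is the square of a single function. This function is univalent and bounded by $1$ on $D(w_i,a/L)$, and its derivative at $w_i$ has modulus in $[a,L]$. Such functions form a normal family with univalent limits.

Given a sequence $(c_k,\eta_k)$, a diagonal argument provides a subsequence along which these finite collections converge, simultaneously for all $\delta=1/m$ and $L=m$, $m\ge2$. If all the limit collections are empty, we have the first alternative. Otherwise we have the second. ∎

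### 3.2. Douady–Hubbard renormalizations

*Proof of Corollary II.* Apply the theorem to the orbit $0,c_1,\dots,c_p$, with $\gamma=1/2$. The domains $W_0,\dots,W_{p-1}$ are disjoint, so only $W_0$ contains the critical point. Hence $P_c^p:W_0\to D(c_p,\epsilon r)$ has degree two.

Let $s=\sqrt{\epsilon r}$. There is a conformal map $\psi:(\mathbb D_s,0)\to(W_0,0)$ with
$$P_c^p(\psi(\zeta))=c_p+\zeta^2 .$$

Put $k=\operatorname{diam}K$. By increasing $C$, we may assume that $k<s^2/4$. Then $K\subset W_0$, since $K$ is connected and invariant under $P_c^p$.

The set $P_c^p(K)=K$ contains a point at distance at least $k/2$ from $c_p$. So there is a $\zeta$ with $|\zeta|\ge\sqrt{k/2}$ and $|\psi(\zeta)|\le k$. The growth theorem gives $|\psi'(0)|\le6\sqrt k$, and then
$$\psi(\mathbb D_{s/2})\subset D(0,12s\sqrt k)\subset D(c_p,13s\sqrt k).$$
The domain $\psi(\mathbb D_{s/2})$ is mapped with degree two onto $D(c_p,s^2/4)$. The modulus of this map is at least $\frac1{2\pi}\log\frac s{52\sqrt k}$, as required. ∎

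## 4. Large derivatives

In this section $f$ satisfies the assumptions of the Local Connectivity Theorem, and $c$ denotes a critical point. Distances and derivatives are spherical. The orbits of $CV$ never meet $\operatorname{Crit}$, since the derivatives along them do not vanish.

There are no parabolic cycles. So, by Sullivan's classification, the critical orbits in the Fatou set stay away from $J=J(f)$. Fix $r_0$ so small that:

- these orbits avoid the $r_0$-neighborhood of $J$;
- distinct critical values are more than $2r_0$ apart;
- every disk of radius $r_0$ misses one of the two cycles of §2.3, and does not contain $J$.

All disks that we pull back below are centered on $J$ and have radius at most $r_0$. Their pull-backs can therefore contain only those critical points and values that lie in $J$.

### 4.1. Simple chains

A *chain* is a sequence $X_0=B(x,R),X_1,X_2,\dots$, where $X_{i+1}$ is a component of $f^{-1}X_i$. Call it *simple up to $j$* if:

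- $X_2,\dots,X_j$ contain no critical points;
- in case $j\ge1$ and $X_1$ contains a critical point, its image lies in $\frac12X_0$.

Then $X_j$ is a topological disk, and $f^j:X_j\to X_0$ is conformal or has a single critical point. The preimage $Y_j\subset X_j$ of $\frac78X_0$ is connected.

**Lemma 4.1.** *There are constants $C_0,M>4$ such that the following holds for every chain that is simple up to $j$.*

*(a) $|Df^j(y)|\le C_0R/\operatorname{diam}Y_j$ for all $y\in Y_j$.*

*(b) If $B'\subset\frac78X_0$ is a disk of radius at least $R/40$, then each component of its preimage in $X_j$ has diameter at least $C_0^{-1}\operatorname{diam}Y_j$.*

*(c) $X_j\supset B(y,C_0^{-1}\operatorname{diam}Y_j)$ for all $y\in Y_j$.*

*(d) Suppose that $x=f(c)$ and $c\in X_1$. Let $W\subset X_j$ be the preimage of $B(x,R/M)$. Then $X_j$ contains every point within distance $\operatorname{diam}W$ of $W$.*

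*Proof.* In suitable Riemann coordinates, $f^j:X_j\to X_0$ is the map $\zeta\mapsto\zeta^\ell$, $\ell\le\deg f$, followed by a disk automorphism from a compact family. The Riemann map of $X_j$ omits one of the two fixed cycles. So (5.2) applies to it, and gives (a)–(c).

In (d), the set $W$ corresponds to a disk about $0$ whose radius tends to zero as $M\to\infty$. Hence (d) also follows from (5.2). ∎

A critical value may enter $X_j$ arbitrarily close to its boundary, where there is no distortion control. The next lemma gets around this by using a second disk, centered on the critical orbit. Put $C_1=C_0+2$.

**Lemma 4.2.** *Let a chain be simple up to $j\ge0$. Let $2\delta\le R\le4\delta$ and $C_1\Lambda\delta<r_0$. Assume that for every critical value $v\in X_j$, the pull-back of $B(f^jv,0.9\delta)$ to $v$ has diameter at most $\Lambda\delta$. Then:*

*(i) $Y_j\subset B(v,C_1\Lambda\delta)$ for every such $v$;*

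*(ii) if $X_{j+1}$ contains a critical point $c$, then the preimage of $Y_j$ in $X_{j+1}$ lies in $\tilde B(c,C_1\Lambda\delta)$.*

*Proof.* The set $L=X_0\cap B(f^jv,0.9\delta)$ is convex. It contains a disk $B'\subset\frac78X_0$ of radius $\delta/10$. To see this, move the center from $f^jv$ toward $x$ by $0.7\delta$, or all the way to $x$ if $x$ is closer than that.

Let $L'\subset X_j$ be the component of the preimage of $L$ containing $v$. By assumption, $\operatorname{diam}L'\le\Lambda\delta$. Since $L'$ is mapped onto $L$, it contains a component of the preimage of $B'$.

By Lemma 4.1(b), $\operatorname{diam}Y_j\le C_0\Lambda\delta$. Also, $L'$ meets $Y_j$. Thus $T=L'\cup Y_j$ is a domain in $X_j$ that contains $v$ and has diameter less than $C_1\Lambda\delta$. This proves (i).

By (i), any two critical values in $X_j$ are less than $2r_0$ apart. So in (ii) there is exactly one, namely $v=f(c)$. Hence $f:X_{j+1}\to X_j$ is a cyclic covering, and $c$ is the only preimage of $v$ in $X_{j+1}$. The preimage of $T$ in $X_{j+1}$ is therefore connected and contains $c$. This gives (ii). ∎

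### 4.2. Returns of the critical orbits

**Lemma 4.3.** *For every $\mu\in(0,1/(4C_1)]$ there is a $\rho\in(0,r_0)$ with the following property. Let $v\in CV$, $c\in\operatorname{Crit}$ and $k\ge1$, and put $x=f^kv$. Assume that*
$$f^{k-1}v\in\tilde B(c,\rho),\qquad 0<100\,\delta\le\rho-\operatorname{dist}(x,f(c)).$$
*Then the pull-back of $B(x,\delta)$ to $v$ has diameter at most $\mu\delta$.*

*Proof.* The orbits of $CV$ miss $\operatorname{Crit}$. So for small $\rho$ the assumption forces $k$ to be large. Choose $\rho$ so that it forces $|Df^k(v)|\ge4C_0/\mu$. We argue by induction on $k$, for all $v$, $c$ and $\delta$ at once.

Put $R=4\delta$ if $f(c)\in B(x,2\delta)$, and $R=2\delta$ otherwise. Pull $X_0=B(x,R)$ back along the orbit of $v$. Then $X_1\subset\tilde B(c,\rho)$, and the chain is simple up to $1$.

If the chain is simple up to $k$, then Lemma 4.1(a) gives
$$\operatorname{diam}Y_k\le\frac{4C_0\delta}{|Df^k(v)|}\le\mu\delta,$$
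and we are done.

Otherwise there is a $j$ with $1\le j<k$ such that the chain is simple up to $j$ and $X_{j+1}$ contains a critical point $c'$. Let $v'\in X_j$ be any critical value. Then
$$f^{j-1}v'\in X_1\subset\tilde B(c,\rho),\qquad\rho-\operatorname{dist}(f^jv',f(c))\ge96\,\delta .$$
So the induction hypothesis applies to the disk $B(f^jv',0.9\delta)$. Thus the assumption of Lemma 4.2 holds with $\Lambda=\mu$.

Since $C_1\mu\le1/4$, that lemma gives
$$Y_j\subset B(f(c'),\delta/4),\qquad f^{k-j-1}v\in\tilde B(c',\delta/4).$$
In particular, $Y_j\subset B(f^{k-j}v,\delta/2)$. As $100\delta\le\rho$, the induction hypothesis applies to this last disk, with $c'$ and $k-j$ in place of $c$ and $k$. Its pull-back to $v$ has diameter at most $\mu\delta/2$. ∎

### 4.3. Backward contraction

Fix $A>1$. Take $\mu=1/(4C_1MA)$ and the corresponding $\rho$. Let $MA\delta\le\rho/25$.

Let $W$ be a component of $f^{-n}\tilde B(c,A\delta)$ that comes within $\delta$ of some $v\in CV$. We prove by induction on $n\ge0$ that $\operatorname{diam}W<\delta$.

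Put $\delta'=MA\delta/4$. Consider the chain that starts with $X_0=B(f(c),4\delta')$ and $X_1=\tilde B(c,4\delta')$, and has $X_{n+1}\supset W$. By Lemma 4.3, on every simple initial segment of this chain with $j\ge1$, the assumption of Lemma 4.2 holds with $\delta'$ in place of $\delta$ and with $\Lambda=\mu$. Note that $C_1\mu\delta'=\delta/16$.

Suppose first that the chain is not simple up to $n+1$. Then for some $j$ with $1\le j\le n$ it is simple up to $j$, and $X_{j+1}$ contains a critical point $c'$. By Lemma 4.2(ii), $W$ lies in a component of $f^{-(n-j)}\tilde B(c',A\delta)$. The induction hypothesis applies to that component.

Suppose now that the chain is simple up to $n+1$, and that $\operatorname{diam}W\ge\delta$. By Lemma 4.1(d), $v\in X_{n+1}$. Then Lemma 4.2(i) gives $W\subset B(v,\delta/16)$, which is a contradiction.

Thus $f$ is backward contracting.

### 4.4. Shrinking of pull-backs

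From now on let $\mu=1/(4C_1)$, and let $\rho$ be the corresponding constant. Put
$$\kappa=\inf_{v\in CV,\ k\ge0}|Df^k(v)|>0,\qquad\Lambda=\max(2,\,2C_0/\kappa),\qquad\delta_1=\frac\rho{400\,C_1\Lambda}.$$
If $CV$ is empty, take $\kappa=1$.

**Lemma 4.4.** *For $v\in CV$, $k\ge0$ and $\delta\le\delta_1$, the pull-back of $B(f^kv,\delta)$ to $v$ has diameter at most $\Lambda\delta$.*

*Proof.* We use induction on $k$; the case $k=0$ is trivial. Pull back $X_0=B(f^kv,2\delta)$. If none of $X_1,\dots,X_k$ contains a critical point, the claim follows from Lemma 4.1(a).

Otherwise let $X_{j+1}$ be the first one that contains a critical point $c$, so that $0\le j<k$. By the induction hypothesis, Lemma 4.2 applies. It gives
$$Y_j\subset B(f^{k-j}v,\,2C_1\Lambda\delta),\qquad f^{k-j-1}v\in\tilde B(c,C_1\Lambda\delta).$$
By Lemma 4.3, the pull-back of this disk to $v$ has diameter at most $2C_1\Lambda\mu\delta\le\Lambda\delta$. ∎

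**Lemma 4.5.** *Let $\omega_n$ be the supremum of the diameters of the components of $f^{-n}B(x,\delta_1)$, over $x\in J$. Then $\omega_n\to0$.*

*Proof.* Consider a sequence of successive pull-backs of $B(x,\delta)$, where $x\in J$ and $\delta\le\delta_1$. We divide it into stages.

In stage $0$ we follow the chain of $B(x,2\delta)$ until it first meets a critical point $c_1$. By Lemmas 4.4 and 4.2, at that moment our pull-back lies in $\tilde B(c_1,s_1)$, where $s_1=C_1\Lambda\delta$.

In stage $i\ge1$ we follow the chain of $B(f(c_i),2s_i)$ through $c_i$, until it first meets a further critical point $c_{i+1}$. By Lemmas 4.3 and 4.2, our pull-back then lies in $\tilde B(c_{i+1},s_{i+1})$, where $s_{i+1}=s_i/4$.

So every member of the sequence lies in the set $Y_j$ of a simple chain, whose initial radius $R$ is $2\delta$ or $2s_i$. By Lemma 4.1(c) and (5.3), $\operatorname{diam}Y_j$ is small whenever $j$ is large or $R$ is small, uniformly over all simple chains. This has two consequences.

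First, for any $\eta>0$ there is a $\delta(\eta)>0$ such that all pull-backs of disks of radius $\delta(\eta)$ centered on $J$ have diameter at most $\eta$.

Second, a sufficiently long sequence of pull-backs of $B(x,\delta_1)$ either contains a long stage or reaches a stage with small $s_i$. In both cases one of its members has diameter less than $\delta(\eta)$. That member meets $J$, so all subsequent ones have diameter at most $\eta$. ∎

Lemma 4.5 rules out Cremer points, since the inverse branch fixing such a point has derivative of modulus one there. It also rules out rotation domains, since an arc of an invariant circle close to $J$ has pull-backs along that circle that do not shrink.

### 4.5. Local connectivity

Assume that $J$ is connected. Then all Fatou components are simply connected, and the periodic ones are attracting. We verify the two conditions of Whyburn's criterion (5.4).

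Let $U$ be a periodic component. Passing to an iterate, which preserves the conclusion of Lemma 4.5, we may assume that $U$ is fixed. On $U$ the map is conjugate to a Blaschke product with an attracting fixed point. So a collar of $\partial U$ in $U$ has coordinates $(t,s)\in\mathbb R/\mathbb Z\times[0,\infty)$ in which
$$f(t,s+1)=(\ell t,s)\quad\text{for some }\ell\ge2.$$
We take the collar to lie in the open $\delta_1/2$-neighborhood of $J$.

Choose $N$ with $\omega_N\le\delta_1/4$. The arcs $\{t\}\times[s,s+N]$ are pull-backs of a compact family of arcs. Each arc of that family splits into a bounded number of pieces of diameter less than $\delta_1/2$. So by Lemma 4.5 there is an $s_*$ such that the arcs with $s\ge s_*$ have diameter at most $\delta_1/4$.

We claim that all arcs $\{t\}\times[s_*,s_*+mN]$ have diameter at most $\delta_1/2$. This follows by induction on $m$. Indeed, the part beyond $s_*+N$ is an $f^N$-pull-back of such an arc with $m-1$ in place of $m$, so its diameter is at most $\omega_N$.

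It follows that the tails $\{t\}\times[s_*+n,\infty)$ have diameter at most $\omega_n$. Hence the curves $s=\text{const}$ converge uniformly to a closed curve, whose image is $\partial U$. So $\partial U$ is locally connected.

Now let $U'$ be a component that first lands on a periodic component $U$ after $n$ steps. The intermediate components are distinct disks, so $f^n:U'\to U$ has degree at most $2^{2\deg f-2}$. Lifting the collar, we see that $\partial U'$ is also the image of a closed curve.

Moreover, this curve consists of a bounded number of arcs, each of which is mapped by $f^n$ into a disk $B(x,\delta_1)$ with $x\in J$. Thus $\operatorname{diam}\partial U'=O(\omega_n)$. When $n$ is large, the complement of a small disk containing $\partial U'$ is connected and meets $J$, so $U'$ lies in that disk.

There are finitely many components for each $n$. Hence only finitely many Fatou components have diameter greater than a given number. The Local Connectivity Theorem is proved. ∎

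## 5. Appendix: classical estimates

For a univalent map $\psi:\mathbb D\to\mathbb C$ with $\psi(0)=0$, the Koebe theorems give
$$\psi(\mathbb D_t)\supset\mathbb D_{t|\psi'(0)|/4},\qquad\frac{|\psi'(0)|\,|\zeta|}{(1+|\zeta|)^2}\le|\psi(\zeta)|\le\frac{|\psi'(0)|\,|\zeta|}{(1-|\zeta|)^2}.\tag{5.1}$$

**Lemma 5.1.** *Let $h:(\mathbb D,0)\to(\mathbb D,0)$ be either a Blaschke product of degree at most $d$, or a univalent map with $|h'(0)|\ge\kappa$, where $\kappa\le1$. Let $0<t<1$ and $\tau=\kappa(t/8)^d$. Then the component of $h^{-1}\mathbb D_\tau$ containing $0$ lies in $\mathbb D_t$.*

*Proof.* The univalent case follows from (5.1).

Let $h$ be a Blaschke product with zeros $a_1,\dots,a_k$. By Chebyshev's theorem, there is an $s\in[0,t]$ with $\prod\big|s-|a_i|\big|\ge(t/4)^k$. We have $s>0$, since one of the zeros is $0$. On the circle $|\zeta|=s$,
$$|h(\zeta)|\ge\prod_i\frac{\big|s-|a_i|\big|}2\ge(t/8)^k\ge\tau .$$
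So the component in question does not cross this circle. ∎

**(5.2) Spherical distortion.** Let $\psi:\mathbb D\to\hat{\mathbb C}$ be univalent and omit two points at distance at least $\sigma$. Then for $t<1$ the map $\psi$ distorts ratios of spherical distances on $\mathbb D_t$ by a bounded factor. Moreover, for $\zeta\in\mathbb D_t$ the image $\psi(\mathbb D)$ contains a disk around $\psi(\zeta)$ of radius comparable with $|D\psi(0)|$. The constants depend only on $t$ and $\sigma$.

To see this, move the omitted points to $0$ and $\infty$ in such a way that $|\psi(0)|\le1$. Then $|\psi'(0)|\le4$, and the Euclidean Koebe theorems apply.

**(5.3) Expansion on the Julia set** (see [Mi]). For every $\eta>0$ there is an $N$ such that $f^nB(y,\eta)\supset J(f)$ for all $y\in J(f)$ and $n\ge N$. Consequently, the diameters of the sets $f^nB(y,\eta)$, $n\ge0$, are bounded below by a positive number depending only on $f$ and $\eta$.

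**(5.4) Whyburn's criterion** (see [Mi, §19]). A continuum in the sphere is locally connected if the following two conditions hold: each complementary component has locally connected boundary, and for every $\eta>0$ only finitely many of these components have diameter greater than $\eta$.
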